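\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\p}{\partial}
\newcommand{\epsi}{\varepsilon}

\begin{document}

\subjclass[2020]{Primary 35J15, 35B65; Secondary 35J25, 35R05}
\keywords{Non-divergence form equations, Lipschitz interfaces, $W^2_p$ estimate and solvability, oblique derivative problem.}

\title[Lipschitz interfaces]{The sharp $W^2_p$ estimate for elliptic equations with Lipschitz interfaces}
\author{Claude}
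\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $p$ for which the $W^2_p$ estimate holds for all non-divergence form elliptic equations in $\bR^d$ whose leading coefficients are VMO on each side of a Lipschitz interface. Neither the Lipschitz constant nor the jump is assumed to be small. The estimate holds if $|1/p-1/2|\le 1/(2\min\{d,5\})$. For every other $p$ it fails for two constant matrices separated by a Lipschitz cone. As an application, we solve the oblique derivative problem in domains with Lipschitz inclusions. We also find the optimal H\"older exponent of solutions.
\end{abstract}
\maketitle

\section{Introduction}

Consider a uniformly elliptic operator
\[
Lu:=a_{ij}D_{ij}u+a_iD_iu+a_0u\quad\text{in }\bR^d,\quad d\ge2,
\]
whose leading coefficients jump across the boundary of a bounded Lipschitz domain $E$ and have vanishing mean oscillation (VMO) on either side. We prove that the estimate
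\begin{equation}\label{est}
\|u\|_{W^2_p(\bR^d)}\le N\big(\|Lu\|_{L_p(\bR^d)}+\|u\|_{L_p(\bR^d)}\big)
\end{equation}
holds for every such operator if and only if $p$ belongs to the following interval:
\[
\begin{array}{c|cccc}
d&2&3&4&\ge5\\ \hline
p&[4/3,\,4]&[3/2,\,3]&[8/5,\,8/3]&[5/3,\,5/2]
\end{array}
\]

Without an interface, \eqref{est} holds for all $p\in(1,\infty)$ by the theory of Chiarenza, Frasca, and Longo \cite{CFL}. Jumps across hyperplanes were treated by Lorenzi \cite{Lo} and Kim \cite{Ki}. Kim and Krylov \cite{KK}, Krylov \cite{Kr}, and Dong \cite{Do} went on to coefficients which are measurable in one direction and VMO in the others, where the direction may depend on the location and the scale. See also \cite{DX} for composite media. These theorems apply to a curved interface only if it is almost flat at small scales, so they exclude even a square inclusion. Some restriction on the discontinuities is needed: for each $p\ne2$, Dong and Kim \cite{DK} found coefficients in the plane, constant on each quadrant, for which \eqref{est} fails.

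For two constant coefficient operators $L^+$ and $L^-$, the classical inequality
\begin{equation}\label{angle}
\int L^+v\,L^-v\,dx\ge\nu^2\int|D^2v|^2\,dx
\end{equation}
of Sobolevskii and Ladyzhenskaya (see \cite{LU,BE}) gives \eqref{est} for $p=2$ and any measurable set $E$. By perturbation it also gives an interval around $2$, whose length depends on the ellipticity constant $\nu$. We are not aware of an earlier result for general Lipschitz interfaces that goes beyond this.

A flatness condition also appears in the theory of rough boundaries. Dong and Li \cite{DL} proved the $W^2_p$ estimate for the oblique derivative problem in domains with a small Lipschitz constant, and showed that it can fail in a wedge when $p$ is large. That problem is formally a degenerate interface problem. If the matrix outside $E$ is $b\otimes b$ for a constant transversal vector $b$, then a bounded solution is constant on the exterior half-lines parallel to $b$, so $b\cdot Du=0$ on $\p E$. Thus \cite{DL} leads to the question of what remains of the $W^2_p$ theory when the Lipschitz constant is large. The model for an answer is the theorem of Jerison and Kenig \cite{JK} on the Dirichlet problem for the Laplacian. There the $W^1_p$ estimate holds in all Lipschitz domains exactly for $p\in[4/3,4]$ if $d=2$ and for $p\in[3/2,3]$ if $d\ge3$. Our interval agrees with theirs for $d=2,3$, but it continues to shrink until $d=5$.

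The main observation is the following. If $L^+u=0$ above a graph and $L^-u=0$ below it, then $L^+u$ and $L^-u$ are supported on opposite sides, and this remains true when $L^-u$ is shifted upward. Applied to a difference of translates of $u$, \eqref{angle} then yields half a derivative of $D^2u$. One-sided translations were used for variational problems in Lipschitz domains by Savar\'e \cite{Sa}; see also \cite{BN}. Since $L^-u$ is $L^+$-harmonic above the graph, the half derivative can be converted into integrability. We do so with Dahlberg's theorem \cite{Da} if $d\le4$, and with the Krylov--Safonov theorem if $d\ge5$. Variable coefficients are handled by the real variable method of Caffarelli--Peral \cite{CP} and Shen \cite{Sh}.

The counterexamples for $d\ge3$ switch between two almost degenerate operators acting on complementary subspaces. Random walks of this kind were studied in \cite{BKS,PPS}, and here the switching must take place across a Lipschitz graph. We bound the resolvent from below by an explicit subsolution. This produces a singular solution because $(L^+-L^-)u$ satisfies the adjoint equation, a structure familiar from the Bellman equation with two operators \cite{BE,CDS}.

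Section \ref{sec2} contains the statements. Section \ref{sec3} develops the tools for two constant matrices, including the translation estimate. The $W^2_p$ estimate is proved in Section \ref{sec4} and applied to the oblique derivative problem in Section \ref{sec5}. The counterexamples are in Section \ref{sec6}, and a real variable lemma is proved in the appendix.

\section{Notation and Main Results}\label{sec2}

We write $x=(x',x^d)$, $\|\cdot\|_p=\|\cdot\|_{L_p(\bR^d)}$, and $p'=p/(p-1)$, and we sum over repeated indices. For a ball $B$, the concentric ball of twice the radius is $2B$. We use the maximal function
\[
\bM_qf(x)=\sup_{B\ni x}\Big(\fint_B|f|^q\Big)^{1/q}.
\]
The positive constants $N$ and $c$ may change from line to line. Set
\[
d_*=\min\{d,5\},\qquad p_*=\frac{2d_*}{d_*-1}.
\]
For $\nu\in(0,1]$, let $\mathbb S_\nu$ be the set of symmetric $d\times d$ matrices with eigenvalues in $[\nu,\nu^{-1}]$. Throughout, $a=(a_{ij})$ is a measurable $\mathbb S_\nu$-valued function on $\bR^d$, and $a_i,a_0\in L_\infty(\bR^d)$.

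\begin{definition}[Two-phase matrices]
We denote by $\cM(\nu)$ the set of functions
\[
\bar a=\chi A^++(1-\chi)A^-,
\]
where $A^\pm\in\mathbb S_\nu$ are constant and $\chi:\bR^d\to[0,1]$ is measurable. We write $\bar a\in\cM(\nu,K)$ if, in some orthonormal coordinates, $\chi$ is the indicator function of $E=\{x^d>\psi(x')\}$, where $\psi$ has Lipschitz constant at most $K$.
\end{definition}

\begin{assumption}[$K,r_0,\theta$]\label{ass}
For every ball $B$ of radius at most $r_0$, there is $\bar a\in\cM(\nu,K)$ such that $\fint_B|a-\bar a|\le\theta$.
\end{assumption}

If $E$ is a bounded Lipschitz domain and $a=a^+1_E+a^-1_{E^c}$ with $\mathbb S_\nu$-valued $a^\pm\in\mathrm{VMO}$, then the assumption holds for some $K$, for every $\theta>0$, and for some $r_0=r_0(\theta)$. In general, the graph and the coordinates may vary with the ball.

\begin{theorem}[$W^2_p$ estimate across Lipschitz interfaces]\label{main}
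For any $K\ge0$ there is $\epsi=\epsi(d,\nu,K)>0$ with the following property. Let $p\in(1,\infty)$ satisfy
\begin{equation}\label{range}
\Big|\frac1p-\frac12\Big|<\frac1{2d_*}+\epsi.
\end{equation}
Then there is $\theta_0=\theta_0(d,p,\nu,K)>0$ such that, under Assumption \ref{ass} $(K,r_0,\theta_0)$, the estimate \eqref{est} holds for all $u\in W^2_p(\bR^d)$, with $N=N(d,p,\nu,K,r_0,\|a_i\|_\infty,\|a_0\|_\infty)$.
\end{theorem}

For the solvability result, let $\Omega$ be a bounded $C^1$ domain with outer normal $n$, and let $\mathcal Bu=b_0u+b_iD_iu$ on $\p\Omega$. We assume that
\begin{align}
&a\text{ agrees near }\p\Omega\text{ with an }\mathbb S_\nu\text{-valued }\tilde a\in\mathrm{VMO}(\bR^d),\qquad a_0\le0,\label{h1}\\
&b_0,b_i\in C^\alpha(\p\Omega),\quad \alpha>\max\{1-1/d,\,1-1/p\},\quad b_in_i>0,\quad b_0>0.\label{h2}
\end{align}

\begin{theorem}\label{solv}
Let $p$ satisfy \eqref{range}. There is $\theta_1=\theta_1(d,p,\nu,K)>0$ such that, under Assumption \ref{ass} $(K,r_0,\theta_1)$, \eqref{h1}, and \eqref{h2}, the problem
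\[
Lu=f\quad\text{in }\Omega,\qquad \mathcal Bu=g\quad\text{on }\p\Omega
\]
has a unique solution $u\in W^2_p(\Omega)$ for any $f\in L_p(\Omega)$ and $g\in W^{1-1/p}_p(\p\Omega)$. Moreover,
\[
\|u\|_{W^2_p(\Omega)}\le N\big(\|f\|_{L_p(\Omega)}+\|g\|_{W^{1-1/p}_p(\p\Omega)}\big),
\]
with $N$ independent of $f$ and $g$.
\end{theorem}

In the next theorem, a \emph{conical operator} is an operator $\bar L=\bar a_{ij}D_{ij}$ with $\bar a\in\cM(\nu,K)$ for some $\nu$ and $K$, whose function $\psi$ is positively homogeneous of degree one. For $\gamma\in(1,2)$, $C^\gamma$ means $C^{1,\gamma-1}$.

\begin{theorem}[Sharpness]\label{sharp}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] If $p\in(1,\infty)$ and $|1/p-1/2|>1/(2d_*)$, then there is a conical operator for which \eqref{est} fails on $C_c^\infty(B_1)$ for every $N$.
\item[(ii)] If $(5-d_*)/2<\gamma<2$, then there are a conical operator $\bar L$ and a bounded function $u\in W^2_2(\bR^d)$ such that $\bar Lu$ is bounded, but $u$ is not $C^\gamma$ in any neighborhood of the origin.
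\end{enumerate}
\end{theorem}

\begin{remark}
Since (i) is local, the cone can be replaced by a bounded Lipschitz domain. Together with Theorem \ref{main}, this gives the table in the introduction.
\end{remark}

\begin{remark}
Let $d\le5$. By the Sobolev embedding, the solutions in Theorem \ref{solv} with $p>p_*$ are $C^\gamma$ for some $\gamma>(5-d)/2$, and by (ii) the number $(5-d)/2$ cannot be increased. So the gradient is H\"older continuous when $d\le3$, while solutions need not be Lipschitz when $d=4$. Safonov \cite{Saf} showed that the Krylov--Safonov exponent can be arbitrarily small for measurable coefficients. By (ii), when $d\ge5$ this already happens for two constant matrices separated by a Lipschitz cone.
\end{remark}

\section{Two-Phase Operators and Translations}\label{sec3}

In this section $\bar a=\chi A^++(1-\chi)A^-\in\cM(\nu)$, and
\[
L^\pm=A^\pm_{ij}D_{ij},\qquad L^0=\tfrac12(L^++L^-),\qquad \bar L=\bar a_{ij}D_{ij},\qquad \tau=2\chi-1.
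\]
For $\lambda\in\{0,1\}$, let $H_\lambda$ be the Fourier multiplier with symbol
\[
\frac{A^+\xi\cdot\xi-A^-\xi\cdot\xi}{A^+\xi\cdot\xi+A^-\xi\cdot\xi+2\lambda}.
\]
This symbol is real and even, and its absolute value is at most $k_0=(1-\nu^2)/(1+\nu^2)<1$. We have
\begin{equation}\label{factor}
\bar L-\lambda=(I+\tau H_\lambda)(L^0-\lambda).
\end{equation}
Since $|\tau|\le1$, the operator $I+\tau H_\lambda$ is invertible on $L_2$, and its inverse has norm at most $(1-k_0)^{-1}$. Put
\[
H=H_0,\qquad T=I+\tau H,\qquad S=T^{-1}.
\]
By Mikhlin's theorem, $\|H\|_{L_p\to L_p}\le N(d,p,\nu)$ for $1<p<\infty$.

We call $p\in(1,\infty)$ \emph{admissible} for $\bar a$ if $\|Sf\|_p\le N_0\|f\|_p$ for all $f\in L_2\cap L_p$. In that case $S$ extends by density to the inverse of $T$ on $L_p$, and two such extensions agree on the intersection of their domains. The constant $N_0$ is unchanged by rigid motions and dilations of $\bar a$. By the Riesz--Thorin theorem, the admissible exponents form an interval.

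\begin{lemma}\label{basic}
The following hold, with constants depending only on $d$, $\nu$, the exponents, and their admissibility constants.
\begin{enumerate}
\item[(i)] There is $\epsi_1(d,\nu)>0$ such that every $p$ with $|1/p-1/2|<\epsi_1$ is admissible, with $N_0=N_0(d,\nu)$.
\item[(ii)] If $p$ is admissible, then so is $p'$.
\item[(iii)] If $p$ is admissible and $f\in L_p(\bR^d)$, then there is $w\in W^2_{p,\mathrm{loc}}(\bR^d)$ with $\bar Lw=f$ and $\|D^2w\|_p\le N\|f\|_p$.
\item[(iv)] If $q<s$ are admissible, $v\in W^2_q(2B)$, and $\bar Lv=0$ in $2B$, then
\[
\Big(\fint_B|D^2v|^s\Big)^{1/s}\le N\Big(\fint_{2B}|D^2v|^q\Big)^{1/q}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By interpolation, $\|H\|_{L_p\to L_p}\le(1+k_0)/2$ for $p$ near $2$, so (i) follows from the Neumann series. For (ii), we have $S^*=(I+H\tau)^{-1}$, and hence
\begin{equation}\label{dual}
S=I-\tau S^*H.
\end{equation}
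If $S$ is bounded on $L_p$, then $S^*$ is bounded on $L_{p'}$, and by \eqref{dual} so is $S$. For (iii), solve $L^0w=Sf$ by the Calder\'on--Zygmund theorem and use \eqref{factor}.

For (iv), we may assume that $B=B_1$ and, after subtracting an affine function, that $\|v\|_{W^2_q(B_2)}\le N\|D^2v\|_{L_q(B_2)}$. Suppose that $v\in W^2_r(B_t)$ for some $r\in[q,s)$ and $t\in(1,2]$. Let $1/r_1=\max\{1/r-1/(2d),1/s\}$ and $\eta\in C_c^\infty(B_t)$. The function $\bar L(\eta v)$ involves only $v$ and $Dv$, so it belongs to $L_r\cap L_{r_1}$ by the Sobolev embedding. Therefore $L^0(\eta v)=S\bar L(\eta v)\in L_{r_1}$, and
\[
\|D^2(\eta v)\|_{r_1}\le N\|v\|_{W^2_r(B_t)}.
\]
Starting from $r=q$, we reach $s$ in at most $2d$ steps.
\end{proof}

The Krylov--Safonov theorem does not apply directly to $W^2_2$ solutions when $d>2$. The $L_2$ estimate allows us to reach them by approximation.

\begin{lemma}\label{KS}
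There is $\alpha_0=\alpha_0(d,\nu)\in(0,1)$ such that, if $u\in W^2_2(B_2)$ and $\bar Lu=0$ in $B_2$, then $\|u\|_{C^{\alpha_0}(B_1)}\le N(d,\nu)\|u\|_{W^2_2(B_2)}$.
\end{lemma}

\begin{proof}
Let $v=\eta u$, where $\eta\in C_c^\infty(B_2)$ equals $1$ in $B_{3/2}$. Let $L_n$ be the operator obtained from $\bar L$ by mollifying $\chi$ at scale $1/n$. Then $(\bar L-L_n)v\to0$ in $L_2$. By Lemma \ref{basic} (iii) with $p=2$, there are $w_n$ with $L_nw_n=(\bar L-L_n)v$ and $\|D^2w_n\|_2\to0$. After subtracting affine functions, $w_n\to0$ in $W^2_2(B_2)$. The function $v+w_n$ satisfies $L_n(v+w_n)=0$ in $B_{3/2}$, so it is smooth there. By \cite[Theorem 9.20 and Corollary 9.24]{GT},
\[
\|v+w_n\|_{C^{\alpha_0}(B_1)}\le N\|v+w_n\|_{L_2(B_{3/2})}.
\]
Now let $n\to\infty$.
\end{proof}

The next lemma is the key estimate. Let $\bar a\in\cM(\nu,K)$ and $\rho(x)=x^d-\psi(x')$, so that $E=\{\rho>0\}$.

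\begin{lemma}[Translation estimate]\label{trans}
If $u\in W^2_2(B_2)$ and $\bar Lu=0$ in $B_2$, then for all $t>0$,
\[
\int_{B_1\cap\{0<\rho<t\}}|L^-u|^2\,dx\le N(d,\nu)\,t\,\|u\|^2_{W^2_2(B_2)}.
\]
\end{lemma}

\begin{proof}
We may assume that $t\le1$ and $\|u\|_{W^2_2(B_2)}=1$. Take $\eta\in C_c^\infty(B_2)$ with $\eta=1$ in $B_1$, and put $v=\eta u$. Then $L^\pm v=g^\pm+f^\pm$, where
\[
g^\pm=\eta L^\pm u,\qquad f^\pm=2A^\pm_{ij}D_i\eta D_ju+uL^\pm\eta.
\]
We have $\|g^\pm\|_2+\|f^\pm\|_{W^1_2(\bR^d)}\le N$. By the equation, $g^+=0$ in $E$ and $g^-=0$ outside $E$.

Write $\delta_tg(x)=g(x-te_d)-g(x)$. If $x\notin E$, then $x-te_d\notin E$. Hence $\delta_tg^-=0$ outside $E$, and
\begin{equation}\label{orth}
\int g^+\,\delta_tg^-\,dx=0.
\end{equation}
Since $(A^+\xi\cdot\xi)(A^-\xi\cdot\xi)$ is real and at least $\nu^2|\xi|^4$, Plancherel's theorem gives
\begin{align*}
\nu^2\|D^2\delta_tv\|_2^2&\le\int(A^+\xi\cdot\xi)(A^-\xi\cdot\xi)\big(2-2\cos(t\xi_d)\big)|\hat v|^2\,d\xi\\
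&=-2\int L^+v\;\delta_tL^-v\,dx.
\end{align*}
By \eqref{orth}, the last integral equals
\[
\int g^+\,\delta_tf^-\,dx+\int(\delta_{-t}f^+)\,L^-v\,dx,
\]
and both terms are at most $Nt$ in absolute value. Thus $\|D^2\delta_tv\|_2^2\le Nt$. Finally, if $0<\rho(x)<t$, then $g^-(x-te_d)=0$. So in this strip
\[
g^-=-\delta_tg^-=\delta_tf^--L^-\delta_tv,
\]
and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

The proof has three steps: a reverse H\"older inequality for solutions of $\bar Lu=0$, the $L_p$ estimate for $\bar L$, and a perturbation argument.

We will use the following fact. If $U$ is a bounded Lipschitz domain and $w$ is harmonic near $\overline U$, then
\begin{equation}\label{dahl}
\|w\|_{L_{2d/(d-1)}(U)}\le N\|w\|_{L_2(\p U)},
\end{equation}
where $N$ depends only on $d$ and the Lipschitz character of $U$. Indeed, by Dahlberg's theorem \cite{Da}, the nontangential maximal function satisfies $\|w^*\|_{L_2(\p U)}\le N\|w\|_{L_2(\p U)}$. On a segment transversal to $\p U$ at $Q$, at distance $t$ from $Q$, we have
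\[
|w|\le\min\big\{w^*(Q),\,Nt^{-(d-1)/2}\|w^*\|_{L_2(\p U)}\big\}.
\]
Raising this to the power $2d/(d-1)$ and integrating in $t$ and $Q$ gives \eqref{dahl}. By a linear change of variables, \eqref{dahl} also holds when $L^+w=0$, with $N$ depending in addition on $\nu$.

\begin{lemma}\label{RH}
There are $p_1>p_*$ and $N$, depending only on $d,\nu,K$, such that, if $\bar a\in\cM(\nu,K)$, $u\in W^2_2(2B)$, and $\bar Lu=0$ in $2B$, then
\begin{equation}\label{rh}
\Big(\fint_B|D^2u|^{p_1}\Big)^{1/p_1}\le N\Big(\fint_{2B}|D^2u|^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By Gehring's lemma \cite[Chapter V]{Gi}, it suffices to prove \eqref{rh} for all balls with $p_*$ in place of $p_1$. By a covering argument, we may also replace $2B$ by a larger multiple of $B$ depending on $K$. For balls away from $\p E$ the estimate is classical. After a translation and a dilation we may therefore assume that $\psi(0)=0$. Put
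\[
Q_s=\{|x'|<s,\ |\rho(x)|<s\},\qquad R=4(K+2).
\]
Then $B_{s/(K+1)}\subset Q_s$ and $Q_4\subset B_R$. Subtracting an affine function and using the Poincar\'e inequality, we are reduced to the following claim: if $\bar Lu=0$ in $B_{2R}$ and $\|u\|_{W^2_2(B_{2R})}\le1$, then $\|D^2u\|_{L_{p_*}(B_{1/(K+1)})}\le N$.

Let $w=L^-u$. Then $w=0$ outside $E$. In $E\cap B_{2R}$ the function $u$ is smooth and $L^+w=0$. By the interior estimate for $L^-$, it is enough to show that
\begin{equation}\label{goal}
\|w\|_{L_{p_*}(Q_2\cap E)}\le N.
\end{equation}
Lemma \ref{trans} and a dilation give
\begin{equation}\label{strip}
\int_{Q_4\cap\{0<\rho<t\}}w^2\,dx\le Nt,\qquad t>0.
\end{equation}

\emph{Case $d\ge5$.} By Lemma \ref{KS}, $\|u\|_{C^{\alpha_0}(B_R)}\le N$. For $x\in Q_2\cap E$, the ball of radius $\rho(x)/(K+1)$ centered at $x$ lies in $Q_4\cap E$, where $L^+u=0$. Hence $|w(x)|\le N\rho(x)^{\alpha_0-2}$. Together with \eqref{strip}, this gives
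\[
\int_{Q_2\cap\{t/2\le\rho<t\}}|w|^{5/2}\,dx\le Nt^{(\alpha_0-2)/2}\,t=Nt^{\alpha_0/2}.
\]
Summing over $t=2,1,1/2,\ldots$, we obtain \eqref{goal}.

\emph{Case $d\le4$.} The sets
\[
U_{s,t}=\{|x'|<s,\ t<\rho(x)<s\},\qquad 2<s<3,\quad 0<t<1,
\]
are Lipschitz domains whose character is controlled by $d$ and $K$. Their closures lie in $Q_4\cap E$. Let $0<t_0<1/2$. Treating the bottom, the top, and the lateral boundary separately, we get from \eqref{strip}
\[
\int_2^3\fint_{t_0}^{2t_0}\|w\|^2_{L_2(\p U_{s,t})}\,dt\,ds\le\frac N{t_0}\int_{Q_3\cap\{0<\rho<2t_0\}}w^2+N\int_{Q_3}w^2\le N.
\]
So $\|w\|_{L_2(\p U_{s,t})}\le N$ for some $s\in(2,3)$ and $t\in(t_0,2t_0)$. By \eqref{dahl}, $\|w\|_{L_{p_*}(Q_2\cap\{\rho>2t_0\})}\le N$. Letting $t_0\to0$ proves \eqref{goal}.
\end{proof}

The remaining two steps use the following lemma. It is a version of results in \cite{CP,Sh,AM}, and its proof is recalled in the appendix.

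\begin{lemma}\label{real}
Let $1\le q<p<s<\infty$, let $0\le F\in L_q(\bR^d)$, and let $G\ge0$ be measurable. Suppose that on each ball $B$ we have $F\le F_1+F_2$, where $F_1,F_2\ge0$ and
\[
\Big(\fint_BF_1^q\Big)^{1/q}\le\inf_BG,\qquad\Big(\fint_BF_2^s\Big)^{1/s}\le N_1\inf_B\bM_qF+\inf_BG.
\]
Then $\|F\|_p\le N(d,p,q,s,N_1)\|G\|_p$.
\end{lemma}

\begin{proposition}\label{model}
Every $p\in(p_1',p_1)$ is admissible for all $\bar a\in\cM(\nu,K)$, with a constant depending only on $d,p,\nu,K$.
\end{proposition}

\begin{proof}
By Lemma \ref{basic} (ii), we may assume that $2<p<p_1$. Let $f\in L_2\cap L_p$, and let $u$ satisfy $L^0u=Sf$ and $D^2u\in L_2$, so that $\bar Lu=f$. Given a ball $B$, use Lemma \ref{basic} (iii) with exponent $2$ to solve $\bar Lw=f1_{2B}$. Then
\[
\Big(\fint_{2B}|D^2w|^2\Big)^{1/2}\le N\inf_B\bM_2f.
\]
Since $\bar L(u-w)=0$ in $2B$, Lemma \ref{RH} gives
\[
\Big(\fint_B|D^2(u-w)|^{p_1}\Big)^{1/p_1}\le N\inf_B\bM_2(D^2u)+N\inf_B\bM_2f.
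\]
Apply Lemma \ref{real} with $q=2$, $s=p_1$, $F=|D^2u|$, and $G=N\bM_2f$. We get $\|Sf\|_p\le N\|D^2u\|_p\le N\|f\|_p$.
\end{proof}

We state the last step for a general family of models, since Section \ref{sec5} needs it for $\cM(\nu)$ as well.

\begin{proposition}\label{pert}
Let $\mathcal C\subset\cM(\nu)$, and let $J$ be an open interval each of whose points is admissible for all $\bar a\in\mathcal C$, with a constant uniform in $\bar a$. For each $p\in J$ there is $\theta>0$, depending only on $d,p,\nu,J$, and these constants, with the following property. If for every ball $B$ of radius at most $r_0$ there is $\bar a\in\mathcal C$ with $\fint_B|a-\bar a|\le\theta$, then \eqref{est} holds for all $u\in W^2_p(\bR^d)$. The constant $N$ depends in addition only on $r_0$, $\|a_i\|_\infty$, and $\|a_0\|_\infty$.
\end{proposition}

\begin{proof}
Fix $q<q_1<p<s$ in $J$. Suppose first that $u\in W^2_p(\bR^d)$ is supported in a ball $B^*$ of radius $r_0$, and put $f=a_{ij}D_{ij}u$. Given a ball $B$, let $\bar a\in\mathcal C$ be the matrix associated with $2B$ if $2B$ has radius at most $r_0$, and with $B^*$ otherwise. In both cases $\fint_{2B}|a-\bar a|1_{B^*}\le\theta$. Since $\bar Lu=f+(\bar a_{ij}-a_{ij})D_{ij}u$ and the coefficients are bounded, H\"older's inequality gives
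\[
\Big(\fint_{2B}|\bar Lu|^q\Big)^{1/q}\le N\inf_BG_0,\qquad G_0:=\bM_qf+\theta^{1/q-1/q_1}\bM_{q_1}(D^2u).
\]
Use Lemma \ref{basic} (iii) with exponent $q$ to solve $\bar Lw=1_{2B}\bar Lu$, and apply Lemma \ref{basic} (iv) to $u-w$. This yields
\begin{align*}
\Big(\fint_{2B}|D^2w|^q\Big)^{1/q}&\le N\inf_BG_0,\\
\Big(\fint_B|D^2(u-w)|^s\Big)^{1/s}&\le N\inf_B\bM_q(D^2u)+N\inf_BG_0.
\end{align*}
By Lemma \ref{real} and the maximal function theorem,
\[
\|D^2u\|_p\le N\|f\|_p+N\theta^{1/q-1/q_1}\|D^2u\|_p,
\]
with $N$ independent of $\theta$. For small $\theta$ the last term is absorbed.

For a general $u$, apply this estimate to $\zeta_ju$, where $\{\zeta_j\}$ is a partition of unity subordinate to balls of radius $r_0$ with bounded overlap. Summing the $p$th powers gives $\|D^2u\|_p\le N(\|Lu\|_p+\|u\|_{W^1_p(\bR^d)})$, and \eqref{est} follows by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
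Let $\epsi=1/p_*-1/p_1$. Then \eqref{range} says that $p\in(p_1',p_1)$. By Proposition \ref{model}, we can apply Proposition \ref{pert} with $\mathcal C=\cM(\nu,K)$ and $J=(p_1',p_1)$.
\end{proof}

\section{Application: Solvability}\label{sec5}

We use the following special case of \cite[Theorems 2.3 and 2.4]{DL}. Let $q\in(1,\infty)$, let $\Omega$ be a bounded $C^1$ domain, and suppose that $a\in\mathrm{VMO}$, $a_0\le0$, and \eqref{h2} holds with $q$ in place of $p$. Then
\[
(L,\mathcal B):W^2_q(\Omega)\to Y_q:=L_q(\Omega)\times W^{1-1/q}_q(\p\Omega)
\]
is an isomorphism, and
\begin{equation}\label{bdry}
\|u\|_{W^2_q(\Omega)}\le N\big(\|(Lu,\mathcal Bu)\|_{Y_q}+\|u\|_{L_q(\Omega)}\big),
\end{equation}
where $N$ depends on $a$ only through $\nu$ and its VMO modulus.

\begin{proof}[Proof of Theorem \ref{solv}]
\emph{Step 1: the index is zero.} Let $q\in\{2,p\}$. Choose $\zeta\in C_c^\infty(\Omega)$ such that $a=\tilde a$ near the support of $1-\zeta$ in $\overline\Omega$. Apply Theorem \ref{main} to $\zeta u$, and apply \eqref{bdry}, with leading coefficients $\tilde a$, to $(1-\zeta)u$. After interpolation we obtain \eqref{bdry} for $L$, provided $\theta_1$ is small.

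For $s\in[0,1]$, the matrix $sa+(1-s)I$ satisfies the same hypotheses as $a$. Hence the corresponding operators $(L_s,\mathcal B):W^2_q(\Omega)\to Y_q$ satisfy \eqref{bdry}, so they have closed range and finite dimensional kernel. They depend continuously on $s$, and for $s=0$ we have an isomorphism. By the stability of the index \cite[Chapter IV, Theorem 5.17]{Ka}, $(L,\mathcal B)$ is Fredholm of index zero.

\emph{Step 2: approximation.} Let $a^n$ be the mollification of $a$ at scale $1/n\le r_0/2$, and let $L_n$ be the operator $L$ with $a^n$ in place of $a$. We claim that \eqref{bdry} holds for $L_n$ with $q=2$, uniformly for large $n$.

Given a ball $B_r(x)$ with $r\le r_0/2$, let $\bar a\in\cM(\nu,K)$ be associated with the concentric ball of radius $2\max\{r,1/n\}$. Its mollification $\bar a^n$ belongs to $\cM(\nu)$, and
\[
\fint_{B_r(x)}|a^n-\bar a^n|\le N(d)\theta_1.
\]
This follows from Young's inequality if $r\ge1/n$, and from the pointwise bound $|a^n-\bar a^n|\le N\theta_1$ in $B_r(x)$ if $r<1/n$. By Lemma \ref{basic} (i) and Proposition \ref{pert} with $\mathcal C=\cM(\nu)$, the estimate \eqref{est} with exponent $2$ holds uniformly for $L_n$ if $\theta_1$ is small. Near $\p\Omega$, $a^n$ is the mollification of $\tilde a$, whose VMO modulus is controlled by that of $\tilde a$. The claim now follows as in Step 1.

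\emph{Step 3: the case $p=2$.} Let $f\in L_\infty(\Omega)$ and let $g$ be the restriction of a smooth function. Choose $q>d$ with $\alpha>1-1/q$. Since $a^n$ is smooth, there is $u_n\in W^2_q(\Omega)\subset C^1(\overline\Omega)$ with $L_nu_n=f$ and $\mathcal Bu_n=g$.

Put $v=C_2-C_1e^{\mu x^1}$. Choosing $\mu$, $C_1$, and $C_2$ large in this order, independently of $n$, we have $v>0$, $L_nv\le-1$, and $\mathcal Bv\ge1$. Let $A>\sup|f|+\sup|g|$ and $w=\pm u_n-Av$. Then $L_nw\ge0$ and $\mathcal Bw<0$. If $\max w>0$, then by \cite[Theorem 9.1]{GT} the maximum is attained at a boundary point. At that point $b_iD_iw\ge0$ and $b_0w>0$, which contradicts $\mathcal Bw<0$. Thus $|u_n|\le Av$.

By Step 2, the $u_n$ are bounded in $W^2_2(\Omega)$. Since $a^n\to a$ boundedly a.e., any weak limit $u$ satisfies $Lu=f$ and $\mathcal Bu=g$. So the range of $(L,\mathcal B)$ is dense in $Y_2$, and by Step 1 this operator is an isomorphism of $W^2_2(\Omega)$ onto $Y_2$.

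\emph{Step 4: general $p$.} If $p>2$, the kernel in $W^2_p(\Omega)\subset W^2_2(\Omega)$ is trivial. If $p<2$, the range contains $Y_2$, which is dense in $Y_p$. In both cases Step 1 shows that $(L,\mathcal B)$ is an isomorphism of $W^2_p(\Omega)$ onto $Y_p$.
\end{proof}

\section{Sharpness}\label{sec6}

Theorem \ref{sharp} is a consequence of the following construction.

\begin{lemma}\label{example}
Let $P>p_*$ and $(5-d_*)/2<\gamma<2$. There are a conical operator $\bar L$ and a function $u\in W^2_2(\bR^d)\cap L_\infty$ such that $\bar Lu\in L_2\cap L_\infty$, $D^2u\notin L_P$, and $u$ is not $C^\gamma$ in any neighborhood of the origin.
\end{lemma}

\begin{proof}[Proof for $d=2$]
Choose $\lambda$ with $1/2<\lambda<\min\{\gamma-1,1-2/P\}$, and then $\sigma\in(0,\pi/2)$ so small that $\varphi_0=\pi-\sigma$ satisfies $\lambda\varphi_0>\pi/2$. Let
\[
E=\{x^2>-|x^1|\cot\sigma\},\qquad L^+=\Delta,\qquad L^-=\kappa D_{11}+D_{22},
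\]
where $\kappa>0$. Using principal branches, define
\[
v=\operatorname{Re}(x^2+ix^1)^{1+\lambda}\ \text{ in }E,\qquad v=C\operatorname{Re}(-x^2+i\kappa^{-1/2}x^1)^{1+\lambda}\ \text{ outside }E.
\]
Both expressions are even in $x^1$ and solve the respective equations. On the ray through $(\sin\sigma,-\cos\sigma)$, their gradients are parallel to
\[
(-\sin\lambda\varphi_0,\ \cos\lambda\varphi_0)\quad\text{and}\quad(\kappa^{-1/2}\sin\lambda\varphi_1,\ \cos\lambda\varphi_1),
\]
where $\varphi_1=\arctan(\kappa^{-1/2}\tan\sigma)$. As $\kappa$ runs over $(0,\infty)$, the quantity $\kappa^{-1/2}\tan\lambda\varphi_1$ takes all positive values, in particular the value $-\tan\lambda\varphi_0$. So we can choose $\kappa$ and $C$ so that the gradients agree on $\p E$. By Euler's identity the values agree too.

Thus $v\in C^1(\bR^2)\cap W^2_{2,\mathrm{loc}}$, $\bar Lv=0$, and $v$ is homogeneous of degree $1+\lambda$. Take $u=\eta v$, where $\eta\in C_c^\infty(\bR^2)$ equals $1$ near the origin.
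\end{proof}

\begin{proof}[Proof for $d=3,4,5$]
Write $x=(y,z)\in\bR^k\times\bR^2$, where $k=d-2$. The assumptions on $P$ and $\gamma$ allow us to fix $\beta$ with
\begin{equation}\label{beta}
\frac{d-3}2<\beta<\min\Big\{d-2-\frac dP,\ d-4+\gamma\Big\}.
\end{equation}

\emph{Step 1: a subsolution.} For $y\ne0$ let
\[
\omega=1+\frac{y^1}{|y|},\qquad s=\frac{|z|}{|y|},
\]
and let $U$ be the open cone $\{y\ne0,\ \omega>0\}$. If $k=2,3$, choose $\mu\le1$ with $(3-k)/2<\mu<\beta+2-k$. A computation in polar coordinates gives, in $U$,
\begin{multline*}
|y|^{\beta+2}\Delta_y\big(|y|^{-\beta}\omega^\mu\big)\\
=\big[\beta(\beta+2-k)-\mu(\mu+k-2)\big]\omega^\mu+\mu(2\mu+k-3)\omega^{\mu-1}.
\end{multline*}
Both coefficients are positive and $\omega^{\mu-1}\ge1/2$, so the right-hand side has a positive lower bound. If $k=1$, take $\mu=1$. Then $\omega=2$ in $U$ and the left-hand side equals $2\beta(\beta+1)$. In all cases we can therefore fix a small $\sigma\in(0,1/2)$ such that
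\[
h(y):=|y|^{-\beta}\big(\omega^\mu-(2\sigma)^\mu\big)\quad\text{satisfies}\quad\Delta_yh\ge c|y|^{-\beta-2}\quad\text{in }U.
\]

Next fix a nonnegative $G\in C^\infty(\bR^2)$ which equals $C+\log|\zeta|-1/|\zeta|$ for $|\zeta|\ge\sigma/2$, where $C$ is large. Then $G\to\infty$ at infinity, and $\Delta G=-|\zeta|^{-3}$ for $|\zeta|\ge\sigma/2$. Define
\[
\Phi=h(y)-\delta|y|^{-\beta}G(z/|y|),\qquad Z=\{x\in U:\Phi(x)\ge0\}.
\]
The function $\Phi$ is smooth in $U$ and homogeneous of degree $-\beta$. Fix $\delta>0$ so small that $\Phi>0$ at some point and
\[
\Delta_y\Phi\ge c|y|^{-\beta-2}\quad\text{in }U\cap\{s\le3\}.
\]
We also have
\[
\Delta_z\Phi=\delta s^{-3}|y|^{-\beta-2}>0\quad\text{in }U\cap\{s\ge\sigma/2\}.
\]
On $Z$ we have $\omega\ge2\sigma$, and $s$ is bounded because $\delta G\le2$. So $Z\cap\p B_1$ is a compact subset of $U$, and $|y|\ge c|x|$ on $Z$. By compactness and homogeneity, for a small $\kappa>0$ the operators
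\[
L^+=\Delta_y+\kappa\Delta_z,\qquad L^-=\kappa\Delta_y+\Delta_z
\]
satisfy
\begin{equation}\label{two}
\begin{aligned}
L^+\Phi&\ge c|x|^{-\beta-2}\quad\text{in }Z\cap\{s\le3\},\\
L^-\Phi&\ge c|x|^{-\beta-2}\quad\text{in }Z\cap\{s\ge\sigma/2\}.
\end{aligned}
\end{equation}

We choose the interface so that it meets $Z$ only where both inequalities hold. Let
\[
E=\{F>0\},\qquad F=y^1+(1-\sigma)|y|-|z|,\qquad\chi=1_E.
\]
The function $F$ is Lipschitz and homogeneous of degree one, and $\p F/\p y^1\ge\sigma$ a.e. Hence $E$ is the region above a Lipschitz graph in the direction $y^1$, and $\bar L=\chi L^++(1-\chi)L^-$ is a conical operator.

On $Z$ we have $F=|y|(\omega-\sigma-s)$. Thus $F\ge c|x|$ on $Z\cap\{s\le\sigma/2\}$ and $F\le-c|x|$ on $Z\cap\{s\ge3\}$. Let $L_n$ be obtained from $\bar L$ by mollifying $\chi$ at scale $1/n$. Given $r>0$, for large $n$ we have $L_n=L^+$ on the first of these sets and $L_n=L^-$ on the second, outside $B_r$. By \eqref{two},
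\begin{equation}\label{sub}
L_n\Phi\ge c|x|^{-\beta-2}\quad\text{in }Z\setminus B_r\quad\text{for all large }n,
\end{equation}
where $c$ is independent of $r$ and $n$.

\emph{Step 2: a lower bound for the resolvent.} By \eqref{factor} with $\lambda=1$, the operators $\mathcal R=(1-\bar L)^{-1}$ and $\mathcal R_n=(1-L_n)^{-1}$ are uniformly bounded from $L_2$ to $W^2_2(\bR^d)$. Moreover,
\[
\mathcal R_nf-\mathcal Rf=\mathcal R_n(L_n-\bar L)\mathcal Rf\to0\quad\text{in }W^2_2(\bR^d).
\]
If $f\in L_2\cap L_\infty$, then by interior estimates $\mathcal R_nf$ belongs to $W^2_{q,\mathrm{loc}}$ for all finite $q$ and tends to zero at infinity. The maximum principle shows that $\mathcal R_n$ preserves nonnegativity and does not increase the $L_\infty$ norm. Hence the same is true of $\mathcal R$.

On $Z$ we have $\Phi\le N|x|^{-\beta}$. So, by \eqref{sub}, we can fix $C_0>0$ so large that $O=\{x\in U:\Phi>C_0\}$ is contained in $B_1$ and, for every $r>0$ and all large $n$,
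\[
(L_n-1)(\Phi-C_0)\ge0\quad\text{in }O\setminus\overline{B_r}.
\]
Fix a ball $B'$ whose closure lies in $\{x\in U:\Phi>C_0+1\}$.

For small $r$, let $v_n=\mathcal R_n1_{B_{2r}}\ge0$. Comparison with $c(4r^2-|x|^2)$ in $B_{2r}$ gives $v_n\ge cr^2$ on $\p B_r$. At each boundary point of $O\setminus\overline{B_r}$, either $\Phi=C_0$, or $|x|=r$ and $\Phi\le Nr^{-\beta}$. A second comparison therefore gives $v_n\ge cr^{2+\beta}(\Phi-C_0)$ in $O\setminus\overline{B_r}$. Letting $n\to\infty$, we obtain
\begin{equation}\label{lower}
\int_{B'}\mathcal R1_{B_{2r}}\,dx\ge cr^{2+\beta}\quad\text{for all small }r.
\end{equation}

\emph{Step 3: the singular solution.} Take $\phi\in C_c^\infty(\bR^d)$ with $\phi\ge1_{B'}$, and let $m=\mathcal R^*\phi\in L_2$, where $\mathcal R^*$ is the adjoint of $\mathcal R$ on $L_2$. Then $m\ge0$, and by \eqref{lower},
\begin{equation}\label{mass}
\int_{B_{2r}}m\,dx=\int\phi\,\mathcal R1_{B_{2r}}\,dx\ge cr^{2+\beta}.
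\end{equation}
Since $\int m(1-\bar L)\zeta=\int\phi\zeta$ for all $\zeta\in W^2_2(\bR^d)$, we have in the sense of distributions
\begin{equation}\label{adj}
(1-L^+)(\chi m)+(1-L^-)\big((1-\chi)m\big)=\phi.
\end{equation}
Define
\[
u=(1-L^-)^{-1}(\chi m)\in W^2_2(\bR^d),\qquad g=(1-L^-)^{-1}\phi.
\]
The function $g$ belongs to the Schwartz class. Applying $(1-L^-)^{-1}$ to \eqref{adj} gives $(1-L^+)u=g-(1-\chi)m$. Since $\chi(1-\chi)=0$, it follows that
\[
(1-\bar L)u=\chi g,\qquad(L^+-L^-)u=m-g.
\]
By the first identity, $u=\mathcal R(\chi g)$ is bounded and $\bar Lu\in L_2\cap L_\infty$.

If $D^2u\in L_P$, then $m\in L_P$ by the second identity, so $\int_{B_{2r}}m\le Nr^{d-d/P}$. If $u$ is $C^\gamma$ near the origin, then $|u-\ell|\le N|x|^\gamma$ there for some affine function $\ell$. Testing the second identity with $\eta(x/r)$, where $1_{B_2}\le\eta\in C_c^\infty(B_3)$, we get
\[
\int_{B_{2r}}m\,dx\le Nr^{-2}\int_{B_{3r}}|u-\ell|\,dx+Nr^d\le Nr^{d-2+\gamma}.
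\]
In view of \eqref{beta}, each of these bounds contradicts \eqref{mass} as $r\to0$.
\end{proof}

\begin{proof}[Proof for $d>5$]
Write $x=(\tilde x,x'')\in\bR^5\times\bR^{d-5}$. Take the five-dimensional example, add $\Delta_{x''}$ to both $L^+$ and $L^-$, and replace $E$ by $E\times\bR^{d-5}$. The function $u(\tilde x)\eta(x'')$, where $\eta\in C_c^\infty(\bR^{d-5})$ equals $1$ near the origin, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Part (ii) is contained in Lemma \ref{example}. For (i), let $P=\max\{p,p'\}>p_*$, and take $\bar L$ and $u$ from Lemma \ref{example}. For $t\in[0,1]$, the operator
\[
\bar L_t=(1-t)L^0+t\bar L=T_tL^0,\qquad T_t=I+t\tau H,
\]
is conical. We claim that \eqref{est} fails on $C_c^\infty(B_1)$ for some $t$.

Suppose not. Since the coefficients are invariant under dilations, scaling removes the lower order term and gives $\|D^2v\|_p\le N_t\|\bar L_tv\|_p$ for all $v\in C_c^\infty(\bR^d)$. As $L^0C_c^\infty$ is dense in $L_p$, each $T_t$ is bounded below on $L_p$. The bound is uniform in $t$ by continuity and compactness. Since $T_0=I$, the method of continuity shows that every $T_t$ is invertible on $L_p$. Then $I+tH\tau$ is invertible on $L_{p'}$, and by the identity in \eqref{dual} so is $T_t$.

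Hence the operators $T_t$ are uniformly bounded below on the Banach space $L_2\cap L_P$, and a second use of the method of continuity shows that $T_1$ maps this space onto itself. Now $T_1L^0u=\bar Lu\in L_2\cap L_P$, and $T_1$ is injective on $L_2$. Therefore $L^0u\in L_P$, and so $D^2u\in L_P$. This contradicts Lemma \ref{example}.
\end{proof}

\appendix

\section{The Real Variable Lemma}

\begin{proof}[Proof of Lemma \ref{real}]
The set $E_t=\{\bM_qF>t\}$ is open, and $|E_t|\le Nt^{-q}\|F\|_q^q$. Let $\{Q_j\}$ be its Whitney cubes, with side lengths $l_j$ and $\operatorname{dist}(Q_j,E_t^c)\le4\sqrt d\,l_j$. Let $B^j$ be the ball concentric with $Q_j$ of radius $6\sqrt d\,l_j$. It contains a point outside $E_t$.

If a ball meets $Q_j$ and is not contained in $B^j$, then a fixed multiple of it contains $B^j$. The average of $F^q$ over such a ball is therefore at most $N(d)t^q$. So for large $\Lambda$ we have $\bM_q(F1_{B^j})>\Lambda t$ on $Q_j\cap E_{\Lambda t}$.

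Let $\sigma\in(0,1)$, and suppose that $G\le\sigma t$ at some point of $Q_j$. We use the decomposition of $F$ on $B^j$, together with the weak type $(q,q)$ and $(s,s)$ bounds for $\bM_q$, to get
\[
|Q_j\cap E_{\Lambda t}|\le N(\sigma^q+\Lambda^{-s})|Q_j|.
\]
The other cubes are contained in $\{G>\sigma t\}$. Hence
\[
|E_{\Lambda t}|\le N(\sigma^q+\Lambda^{-s})|E_t|+|\{G>\sigma t\}|.
\]
Choose $\Lambda$ and then $\sigma$ so that $N\Lambda^p(\sigma^q+\Lambda^{-s})\le1/2$. Since $p>q$, the integral $I(t_1)=\int_0^{t_1}t^{p-1}|E_t|\,dt$ is finite for every $t_1>0$, and
\[
I(t_1)\le I(\Lambda t_1)\le\tfrac12I(t_1)+N\|G\|_p^p.
\]
Letting $t_1\to\infty$ gives $\|F\|_p\le\|\bM_qF\|_p\le N\|G\|_p$.
\end{proof}

\end{document}
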